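# Private halfspace learning and linear feasibility at nearly linear cost in the dimension

Claude

*Autonomous unpublished manuscript*

## Abstract

We give an $(\varepsilon,\delta)$-differentially private proper learner for halfspaces over $\{-U,\dots,U\}^d$ that reaches error $\alpha$ from $\tilde O\big(d(\log\frac1\delta+\log\log U)/(\alpha\varepsilon)\big)$ examples. Earlier bounds were at least quadratic in $d$, even on the Boolean cube. More generally, for any system of integer linear inequalities, we privately find a point that violates only $\tilde O\big(d(\log\frac1\delta+\log\log U)/\varepsilon\big)$ more of them than the optimum. The dependence on $d$ is optimal up to logarithmic factors. The proof is a counting argument that, like the algorithm of Peña and Soheili, uses diagonal rescalings. The results are information-theoretic: no polynomial running time is claimed.

## 1. Introduction

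A mechanism $\mathcal A$ is $(\varepsilon,\delta)$-differentially private (DP) if $\Pr[\mathcal A(S)\in O]\le e^\varepsilon\Pr[\mathcal A(S')\in O]+\delta$ for all events $O$ and all inputs $S,S'$ of length $n$ that differ in one entry. Throughout, $\varepsilon\in(0,1]$ and $\alpha,\beta,\delta\in(0,\frac12]$.

### Previous results

Without privacy, $\Theta(d)$ examples suffice to learn a halfspace to constant accuracy. The private sample complexity was posed as an open problem in [3, §6]. The table lists the best bounds I know, omitting $\alpha,\beta,\varepsilon,\delta$ and lower-order logarithms.

| Source | Examples |
|---|---|
| Exponential mechanism, Kasiviswanathan et al. [1] | $d^2\log U$ |
| Beimel, Moran, Nissim, Stemmer [2] | $d^{4.5}\,2^{O(\log^*U)}$ |
| Kaplan, Mansour, Stemmer, Tsfadia [3] | $d^{2.5}\,2^{O(\log^*U)}$ |
| Nissim, Tsfadia, Yan [4] | $d^{5.5}\log^*U$ |
| Chu and Zhang [7], applied at the worst-case grid margin | $d^2\sqrt{\log U}$ |
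| **This paper** | $d\log\log U$ |

For feasible integer linear systems, Kaplan, Mansour, Moran, Stemmer and Tur [5] observed that $\Omega(d)$ violated constraints are unavoidable. The method of [3] violates about $d^{2.5}2^{O(\log^*U)}$. In polynomial time, Ene, Nguyen, Nguyen and Vladu [6] violate about $d^4\sqrt{\log U}$.

With margin $\rho$, the exponential mechanism violates about $d\log(1/\rho)$ constraints, and the polynomial-time algorithm of [7] about $d^{3/2}\sqrt{\log(1/\rho)}$. Integer data can force $\log(1/\rho)=\Omega(d\log(dU))$, so both bounds become quadratic.

Moran and Yan [8] recently obtained linear dependence on $d$ for learning subspaces. They also gave a general learner whose cost is nearly linear in the Littlestone dimension. For halfspaces that dimension is $\Omega(d^2)$ already on the Boolean cube [9]. The introduction of the recent preprint [10] describes the halfspace question as unresolved. I have seen only an excerpt of [10], so the comparison above does not cover its theorems.

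### New results

Below, $\tilde O$ hides a fixed power of the logarithm of $n$ and of the enclosed expression.

**Theorem A (real data).** Let $0<\rho\le\frac12$. The input $S$ consists of $n$ affine functions $s_i(x)=a_i^Tx-b_i$ on $\mathbb R^d$, with Euclidean norms $|a_i|\le1$. Put
$$\operatorname{viol}_S(x)=\#\{i:s_i(x)\le0\},\qquad \mathrm{OPT}_\rho=\min_{|x|\le1}\#\{i:s_i(x)<\rho\}.$$
There is an $(\varepsilon,\delta)$-DP mechanism whose output $\hat x$ satisfies, with probability at least $1-\beta$,
$$\operatorname{viol}_S(\hat x)\le \mathrm{OPT}_\rho+O\!\left(\frac{d(\lambda+q)q^5+q^2\log(1/\beta)}{\varepsilon}\right),$$
where $\lambda=O(\log\frac1\delta+\log\log\frac{4n}\rho)$ and $q=O(\log(2nd\lambda))$.

Write $\lambda_U=\log\frac1\delta+\log\log(4U)$.

**Theorem B (exact linear feasibility).** The input consists of $n$ inequalities $a_i^Tz\ge b_i$ in $d$ variables, with integer coefficients in $[-U,U]$. Let $\mathrm{OPT}$ be the least number of them violated by a point of $\mathbb R^d$. There is an $(\varepsilon,\delta)$-DP mechanism that, with probability at least $1-\beta$, outputs a rational point violating at most
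$$\mathrm{OPT}+\tilde O\big((d\lambda_U+\log(1/\beta))/\varepsilon\big)$$
of them. Neither feasibility nor a margin is assumed.

**Theorem C (learning).** Halfspaces over $\{-U,\dots,U\}^d$ have a proper $(\varepsilon,\delta)$-DP PAC learner with error $\alpha$, confidence $1-\beta$, and sample complexity
$$\tilde O\big((d\lambda_U+\log(1/\beta))/(\alpha\varepsilon)\big).$$
In the agnostic setting it suffices to add the non-private term $O((d+\log(1/\beta))/\alpha^2)$.

Theorem C matches the VC lower bound $\Omega(d/\alpha)$ in its dependence on $d$, up to logarithms. It improves on the $\log^*$ bounds in the table unless $\log\log U$ exceeds roughly $d^{3/2}$. Section 6 recalls why the term $d\log(1/\delta)/\varepsilon$ in Theorem B is necessary.

### The idea

Our construction has a loose analogue in the work of Peña and Soheili [11], who rescale a subspace by a diagonal matrix and trim a coordinate when its scale passes $1/\sigma$. Each coordinate therefore has only $\log(1/\sigma)$ scales. The projection onto the rescaled subspace yields either a solution or a monotone rescaling that improves a potential.

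We let every candidate point $x$ define a diagonal rescaling, namely its inverse slacks, capped at a threshold. This gives a data-dependent measure of total mass about $(n\log(1/\rho))^d$. An exponential mechanism [12] pays only the logarithm of that mass.

The difficulty is that the measure itself could reveal a constraint. We show that at any point where it does, a monotone rescaling of some rank $t$ improves a potential by a large multiple of $t$. Minors of the projection onto the rescaled subspace then bound how much mass can be sent to the same improved point. It follows that revealing points have total probability at most $\delta$.

This comparison of energy and entropy is in the style of a Peierls argument. Our base measure is related to Vaidya's volumetric barrier. Lemma 4 uses a constrained form of the objective behind the Kent–Tyler scatter estimator and Forster's transform. No theorem of [11] is used as a black box.

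## 2. The mechanism

### Parameters

Set
$$N=n+d,\qquad \eta=\rho/\sqrt n,\qquad L=\pi\ln(1+\eta^{-2}),\qquad \lambda=\ln(L/\delta).$$
Let $q$ be the least positive integer with $K:=2^q\ge10^7N^2\lambda q^6$, and put
$$\theta=16(\lambda+5q),\qquad \Delta=4000\,\theta q^4,\qquad \gamma=\frac1{4q^2},\qquad p=\frac\varepsilon8.$$
Then $q=O(\log(N\lambda))$, $L\ge\pi$, and
$$K\ge10^7N^2,\qquad K\ge20Nq\Delta,\qquad K^4Le^{-\theta/16}\le\delta/100.\tag{1}$$

### The diagonal rescaling

We work with $x\in\mathbb C^d$ and output its real part. Complex coordinates make the determinant identities below exact. All matrices are real, and $\|y\|_A^2=y^*Ay$.

Fix a list $T$ of at most $n$ constraints, also called rows. Let $\bar T$ consist of $T$ and $d$ *auxiliary rows*, whose vectors $a_i$ are the standard basis vectors. Define
$$r_i(x)=\sqrt{|s_i(x)|^2+\eta^2}\quad(i\in T),\qquad r_i(x)=1\quad(i\text{ auxiliary}).$$
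In both cases $|r_i(x+y)-r_i(x)|\le|a_i^Ty|$.

Let $V(x)$ have rows $v_i^T=a_i^T/r_i(x)$ for $i\in\bar T$, and set
$$H(x)=V^TV\succeq I,\qquad \Pi(x)=VH^{-1}V^T.$$
Thus $\Pi$ is the orthogonal projection onto the diagonally rescaled column space of the constraint matrix.

For $J\subseteq\bar T$, let $\pi_J(x)$ be the principal minor $\det\Pi(x)_{JJ}$, with $\pi_\emptyset=1$. We use the following standard consequence of the Cauchy–Binet formula (see [13]). If a $d$-element set $B\subseteq\bar T$ is drawn with probability $\det(V_B)^2/\det H$, then
$$\Pr[J\subseteq B]=\pi_J,\qquad\text{and hence}\qquad\sum_{|J|=d-k}\pi_J=\binom dk.\tag{2}$$

### The potential

For $\Sigma\succ0$, let $w_i=1/(r_i(x)^2+a_i^T\Sigma a_i)$ for $i\in T$, and let $w_i=1$ for auxiliary rows. Put
$$Q(x,\Sigma)=\sum_{i\in\bar T}w_ia_ia_i^T,\qquad M(x,\Sigma)=\Sigma^{1/2}Q\,\Sigma^{1/2}.$$
Then $I\preceq Q\preceq H$. Informally, $M$ counts in each direction the hyperplanes that cut the ellipsoid of shape $\Sigma$ around $x$. Each row of $T$ contributes a positive semidefinite matrix of trace at most 1 to $M$.

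Define the *deficiency at level $m$* and the *smoothed loss* by
$$P_m(x,\Sigma)=\operatorname{tr}(mI-M)_+=\max_R\operatorname{tr}\big(R(mI-M)\big),$$
$$\Lambda(x,\Sigma)=\sum_{i\in T}\big(1-(\operatorname{Re}s_i(x))_+\sqrt{w_i}\big),$$
where $R$ ranges over orthogonal projectors. Each term of $\Lambda$ lies in $[0,1]$, and $\Lambda\ge\operatorname{viol}_T(\operatorname{Re}x)$. Set
$$E(x,\Sigma)=|x|+\frac1q\sum_{l=1}^qP_{l\Delta}+\gamma\Lambda,\qquad \Psi(x,\Sigma)=E+\theta\ln\det(\Sigma H(x)),$$
$$\Phi(x)=\min_{\Sigma\succeq H(x)^{-1}}\Psi(x,\Sigma),\qquad \Phi^*(x)=\min_{\Sigma:\,M(x,\Sigma)\succeq2I}\Psi(x,\Sigma).$$

Note that $M\succeq I$ implies $\Sigma\succeq H^{-1}$, so $\Phi\le\Phi^*$. Both constraint sets are closed and contain $2I$, and on them $\Psi\to\infty$ as $\|\Sigma\|\to\infty$, locally uniformly in $x$. The minima are therefore attained and lower semicontinuous in $x$.

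Finally, define
$$\mu_T(x)=\det H(x)\,e^{-\Phi(x)}.$$
We attach a subscript $T$ to the other quantities when needed. Since $\det(\Sigma H)\ge1$ whenever $\Sigma\succeq H^{-1}$,
$$\mu_T(x)\le\det H_T(x)\,e^{-|x|-\gamma\operatorname{viol}_T(\operatorname{Re}x)}.\tag{3}$$

**Mechanism.** Let $f_S=\mathbb E_T\,\mu_T$, where $T$ contains each row of $S$ independently with probability $p$. Draw $x\in\mathbb C^d$ with density proportional to $f_S$, and output $\operatorname{Re}x$.

The expectation is taken before normalizing. Integrability follows from (3) and (4) below.

## 3. Five lemmas

In Sections 3 and 4, $T$ is fixed and arbitrary. We write $\mathbb B(z,R)$ for a closed Euclidean ball.

**Lemma 1 (small steps).**

(a) If $\|y\|_{Q(x,\Sigma)}\le1/K$, then $Q(x+y,\Sigma)\succeq(1-2/K)Q(x,\Sigma)$ and $E(x+y,\Sigma)\le E(x,\Sigma)+1$.

(b) If $\|y\|_{H(x)}\le1/K$, then $(1-2/K)H(x)\preceq H(x+y)\preceq(1+3/K)H(x)$ and $\Phi(x+y)\le\Phi^*(x)+2$.

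*Proof.* (a) For $i\in T$, the vector $u_i=(\operatorname{Re}s_i,\operatorname{Im}s_i,\eta,\sqrt{a_i^T\Sigma a_i})$ has length $w_i^{-1/2}$. The step moves it by $|a_i^Ty|\le|u_i|/K$. Its length therefore changes by a factor within $1\pm1/K$, which gives the bound on $Q$.

It follows that each $P_m$ increases by at most $2dm/K$. The unit vector $u_i/|u_i|$ moves by at most $2/K$, so $\Lambda$ increases by at most $2n/K$. Also $|y|\le1/K$. The total increase of $E$ is at most $(1+2dq\Delta+2n)/K\le1$.

(b) Each $r_i$ changes by a factor within $1\pm1/K$, which gives the bounds on $H$. Let $\Sigma$ attain $\Phi^*(x)$. Since $Q\preceq H$, part (a) applies and gives $M(x+y,\Sigma)\succeq I$. Hence
$$\Phi(x+y)\le\Psi(x+y,\Sigma)\le\Phi^*(x)+1+3\theta d/K\le\Phi^*(x)+2.\qquad∎$$

For a subspace $W\subseteq\mathbb R^d$ of dimension $k\ge1$, a *$W$-flat* is a translate of the complex span of $W$. It carries $2k$-dimensional Lebesgue measure. Let $D_W(x)$ be the determinant of the form $H(x)$ restricted to $W$, computed in an orthonormal basis.

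**Lemma 2 (mass on a flat).** For every $W$-flat $F$ and $z\in F$,
$$\text{(a)}\ \int_{F\cap\mathbb B(z,1)}D_W\le(NL)^k,\qquad\text{(b)}\ \int_{F\cap\mathbb B(z,1)}D_We^{-\Phi}\ge K^{-3k}e^{-\Phi^*(z)}.$$

*Proof.* (a) By Cauchy–Binet,
$$D_W=\sum_{R\subseteq\bar T,\ |R|=k}\frac{\det(A_R|_W)^2}{\prod_{i\in R}r_i^2},$$
where $A_R$ has rows $a_i^T$, $i\in R$. In each nonzero term, substitute $\zeta_i=a_i^Tx$ for $i\in R$. The real Jacobian is exactly the numerator. Each $\zeta_i$ lies in a disc of radius 1, over which $r_i^{-2}$ integrates to at most $L$. There are at most $N^k$ terms.

(b) The ellipsoid $\{x\in F:\|x-z\|_{H(z)}\le1/K\}$ lies in $\mathbb B(z,1)$ and has volume $\pi^kK^{-2k}/(k!\,D_W(z))$. By Lemma 1(b), the integrand on it is at least $\frac12D_W(z)e^{-\Phi^*(z)-2}$. Finally, $2e^2k!\le K^k$. ∎

Take $W=\mathbb R^d$ in (a), use $e^{-|x|}\le e^{1-|z|}$ on $\mathbb B(z,1)$, and integrate over $z$. Since $\int e^{-|z|}dz=(2d)!\operatorname{vol}\mathbb B(0,1)$, we obtain
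$$\int_{\mathbb C^d}\det H(x)\,e^{-|x|}\,dx\le e\,(2d)!\,(NL)^d\le e^{\theta d}.\tag{4}$$

The next lemma shows that a point is unlikely if it can be substantially improved while $d-k$ rows are held fixed. The cost is exponential in $k$ rather than $d$.

**Lemma 3 (counting).** Let $J\subseteq\bar T$ have $d-k$ elements, where $k\ge1$. Let $X_J$ be the set of $x$ for which some $x'$ satisfies
$$|x'-x|\le1,\qquad a_i^Tx'=a_i^Tx\ \ (i\in J),\qquad \Phi^*(x')\le\Phi(x)-\theta k/16.$$
Then
$$\int_{X_J}\pi_J\mu_T\le\big(9NLK^3e^{-\theta/16}\big)^k\int_{\mathbb C^d}\pi_J\mu_T.$$

*Proof.* The set $X_J$ is Borel, by lower semicontinuity and compactness. If the rows of $J$ are dependent, then $\pi_J=0$. Otherwise let $W=\ker A_J$. Jacobi's complementary minor identity gives
$$\pi_J(x)\det H(x)=\frac{\det(A_JA_J^T)}{\prod_{i\in J}r_i(x)^2}\,D_W(x).$$
The fraction is constant on each $W$-flat $F$. By Fubini's theorem, it suffices to prove the inequality on each $F$ with integrand $D_We^{-\Phi}$.

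Fix $z\in F$. For $x\in X_J\cap F\cap\mathbb B(z,1)$, apply Lemma 2(b) at its partner $x'$:
$$e^{-\Phi(x)}\le(K^3e^{-\theta/16})^k\int_{F\cap\mathbb B(z,3)}D_We^{-\Phi}.$$
Multiply by $D_W(x)$, integrate over these $x$, and use Lemma 2(a):
$$\int_{X_J\cap F\cap\mathbb B(z,1)}D_We^{-\Phi}\le(NLK^3e^{-\theta/16})^k\int_{F\cap\mathbb B(z,3)}D_We^{-\Phi}.$$
Now integrate over $z\in F$. The two ball volumes have ratio $9^k$. ∎

**Lemma 4 (monotone rescaling).** Fix $x$, $\Sigma\succ0$ and $m>0$. There is $\Sigma'=\Sigma+Z$ with $Z\succeq0$ such that, writing $t=\operatorname{rank}Z$:

(a) $M(x,\Sigma')\succeq mI$;

(b) $\Lambda(x,\Sigma')-\Lambda(x,\Sigma)\le\operatorname{tr}(Q(x,\Sigma')Z)\le mt$;

(c) $t(m'-m)\le P_{m'}(x,\Sigma)$ for all $m'>m$;

(d) $P_{m'}(x,\Sigma')\le P_{m'}(x,\Sigma)$ for all $m'$.

There is also $\Sigma_0\succ0$ with $M(x,\Sigma_0)=mI$.

*Proof.* The function
$$\varphi(C)=\operatorname{tr}C+\sum_{i\in T}\ln(r_i^2+a_i^TCa_i)-m\ln\det C$$
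has compact sublevel sets in the positive definite cone. Its gradient is $Q(x,C)-mC^{-1}$. An unconstrained minimizer serves as $\Sigma_0$.

Let $\Sigma'$ minimize $\varphi$ subject to $C\succeq\Sigma$, and mark quantities at $\Sigma'$ with a prime. All positive semidefinite directions are feasible at $\Sigma'$, and so is $-Z$. Hence $Y=Q'-m\Sigma'^{-1}$ satisfies $Y\succeq0$ and $\operatorname{tr}(YZ)=0$, so $YZ=0$. This gives (a), and also $\operatorname{tr}(Q'Z)=m\operatorname{tr}(\Sigma'^{-1}Z)\le mt$.

The $i$th term of $\Lambda$ increases by at most
$$1-\sqrt{w_i'/w_i}\le1-w_i'/w_i=w_i'\,a_i^TZa_i.$$
Summing proves (b).

For (c) and (d), replace every $a_i$, including the auxiliary ones, by $\Sigma^{1/2}a_i$, and every shape $C$ by $\Sigma^{-1/2}C\Sigma^{-1/2}$. The weights and the spectra of $M,M'$ are unchanged, and now $\Sigma=I$. Since $YZ=0$, the matrix $M'$ acts as $mI$ on the range of $Z$.

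Let $R$ be an orthogonal projector whose range contains that of $Z$. Then $\Sigma'^{1/2}R\,\Sigma'^{1/2}=R+Z$, and so
$$\operatorname{tr}(RM')=\sum_iw_i'\,a_i^T(R+Z)a_i\ \ge\ \sum_iw_i\,a_i^TRa_i=\operatorname{tr}(RM).\tag{5}$$
The inequality holds termwise. For auxiliary rows it is immediate. For $i\in T$, the same nonnegative number $a_i^TZa_i$ is added to the numerator and denominator of $a_i^TRa_i/(r_i^2+|a_i|^2)\le1$.

If $R$ projects onto the range of $Z$, then (5) gives $\operatorname{tr}(RM)\le mt$, which proves (c).

Part (d) follows from (a) when $m'\le m$. When $m'>m$, let $R$ project onto the eigenspaces of $M'$ with eigenvalues below $m'$. These contain the range of $Z$, so (5) gives
$$P_{m'}(x,\Sigma')=\operatorname{tr}R(m'I-M')\le\operatorname{tr}R(m'I-M)\le P_{m'}(x,\Sigma).\qquad∎$$

**Lemma 5 (a step that avoids the hyperplanes).** Fix $x$, numbers $\omega_i\ge0$, and $C\succeq0$ with $\operatorname{tr}C\le1$. Put $c_i=\sqrt{a_i^TCa_i}$. There is $y\in\mathbb C^d$ such that, with
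$$\xi_i=\max(r_i(x),c_i)^2/r_i(x+y)^2,$$
we have $|a_i^Ty|\le Kc_i$ and $\xi_i\le K$ for all $i\in\bar T$, and $\sum_i\omega_i\xi_i\le8q\sum_i\omega_i$.

*Proof.* Let $y$ be a circular complex Gaussian vector with covariance $C$. We claim that $\Pr[\xi_i>u]\le4/u$ for all $u\ge4$.

If $i$ is auxiliary or $c_i=0$, then $\xi_i=1$. Otherwise $\zeta=a_i^Ty$ has density $e^{-|\zeta|^2/c_i^2}/(\pi c_i^2)$, and the event $\xi_i>u$ confines $\zeta$ to a disc of radius $\max(r_i(x),c_i)/\sqrt u$.

- If $c_i\ge r_i(x)$, that disc has probability at most $1/u$.
- If $c_i<r_i(x)$, the event also forces $|\zeta|\ge r_i(x)/2$. There the density is at most $1/(\pi|\zeta|^2)\le4/(\pi r_i(x)^2)$.

This proves the claim. Consequently $\mathbb E\min(\xi_i,K)\le4+4\ln(K/4)\le4q$. Apply Markov's inequality to each $|a_i^Ty|^2$ and to $\sum_i\omega_i\min(\xi_i,K)$. The probability that some requirement fails is at most $N/K^2+4N/K+1/2<1$. ∎

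## 4. Revealing points have small mass

Call $x$ *bad* for $T$ if $\Phi(x)<\Phi^*(x)$.

**Proposition 6.** For every $T$, $\displaystyle\int_{\rm bad}\mu_T\le\frac\delta{10}\int\mu_T$.

*Proof.* We will show that for every bad $x$ there is $k\in\{1,\dots,d\}$ with
$$\sum_{|J|=d-k}\pi_J(x)\,\mathbf 1[x\in X_J]\ge\tfrac12.\tag{6}$$
Lemma 3, (2) and (1) then give
$$\frac{\int_{\rm bad}\mu_T}{\int\mu_T}\le2\sum_{k=1}^d\binom dk\big(9NLK^3e^{-\theta/16}\big)^k\le2\sum_{k\ge1}\Big(\frac{\delta}{100}\Big)^k\le\frac\delta{10}.$$

Fix a bad $x$, and let $\Sigma$ attain $\Phi(x)$. Unless marked otherwise, quantities are evaluated at $x$ and $\Sigma$.

**Step 1: rescale.** Since $x$ is bad, $M$ has an eigenvalue below 2, so $P_\Delta\ge\Delta/2$. On the other hand, $P_{(q+1)\Delta}\le d(q+1)\Delta\le2^q\Delta/2$. Some $l\in\{1,\dots,q\}$ therefore has $P_{(l+1)\Delta}\le2P_{l\Delta}$.

Apply Lemma 4 with $m=l\Delta$ to obtain $\Sigma'=\Sigma+Z$, and write $Q'=Q(x,\Sigma')$. By (a), the rank $t$ is at least 1. By (c), $P_m\ge t\Delta/2$. In passing to $\Sigma'$, the deficiency $P_m$ drops to zero, no other deficiency increases, and $\Lambda$ increases by at most $q\Delta t$. Thus
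$$E(x,\Sigma')\le E(x,\Sigma)-\frac{t\Delta}{2q}+\gamma q\Delta t=E(x,\Sigma)-1000\,\theta q^3t.\tag{7}$$
Also $\operatorname{tr}Z\le\operatorname{tr}(Q'Z)\le q\Delta d\le K$.

**Step 2: choose a step length.** Put $\tau_i=\Pi_{ii}=v_i^TH^{-1}v_i$, so that $\sum_i\tau_i=d$. Put $z_i=\sqrt{a_i^TZa_i}/r_i$. The function
$$\chi(\nu)=1+\sum_{i:\,z_i>K^{7\nu}}\tau_i$$
takes values in $[1,d+1]$, while $(1+\frac1{64q})^{64q^2}\ge2^q>d+1$. Hence some integer $0\le\nu<64q^2$ satisfies $\chi(\nu)\le(1+\frac1{64q})\chi(\nu+1)$.

Set $h=K^{-7\nu-5}$. Call a row *low* if $hz_i\le K^{-5}$, *high* if $hz_i>K^2$, and *middle* otherwise. Write $\tau(\cdot)$ for the sum of $\tau_i$ over a class, and define
$$\ell=1+\tau(\text{high}),\qquad k=\min(d,\lfloor8\ell\rfloor).$$
By the choice of $\nu$,
$$\tau(\text{middle})\le\ell/(64q).\tag{8}$$

Take $y$ from Lemma 5 with $C=h^2Z$, with $\omega_i=\tau_i$ on middle rows, and with $\omega_i=0$ elsewhere. Here $c_i=hz_ir_i$.

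**Step 3: choose the rows to hold fixed.** Draw a basis $B$ as in (2), and write $v_i=\sum_{j\in B}g_{ij}v_j$. Call $B$ *good* if it has at most $k$ rows that are not low and all $|g_{ij}|\le2N$.

The expected number of rows of $B$ that are not low is $\tau(\text{middle})+\tau(\text{high})\le2\ell$. So the first condition fails with probability at most $1/4$.

If $|g_{ij}|>2N$, then exchanging $j$ for $i$ multiplies the probability of the basis by $g_{ij}^2>4N^2$. Each basis arises from at most $N^2$ exchanges. So the second condition also fails with probability at most $1/4$.

Call $J$ *usable* if it consists of $d-k$ low rows of some good basis. Every good basis contains a usable set, so $\sum_{J\text{ usable}}\pi_J\ge1/2$ by (2). To prove (6), it remains to show that $x\in X_J$ for every usable $J$.

**Step 4: construct the partner.** Fix a usable $J$ and a good basis $B\supseteq J$. Define $y_0$ by
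$$a_j^Ty_0=a_j^Ty\quad(j\in J),\qquad a_j^Ty_0=0\quad(j\in B\setminus J).$$
Set $x'=x+y-y_0$. Then $a_j^Tx'=a_j^Tx$ for $j\in J$.

Low rows satisfy $|v_j^Ty|\le K^{-4}$. Hence every row satisfies $|v_i^Ty_0|\le2NdK^{-4}\le K^{-3}$. Moreover,
$$\|y\|_{Q'}^2\le K^2h^2\operatorname{tr}(Q'Z)\le K^{-7},\qquad\|y_0\|_{Q'}^2\le\|y_0\|_H^2\le NK^{-6}.$$
So $|x'-x|\le\|x'-x\|_{Q'}\le1/K$, and Lemma 1(a) gives
$$M(x',\Sigma')\succeq2I,\qquad E(x',\Sigma')\le E(x,\Sigma')+1.\tag{9}$$

Write $r_i'=r_i(x')$ and $H'=H(x')$. We have $r_i(x+y)\ge r_i/\sqrt K$ and $r_i'\ge r_i(x+y)-K^{-3}r_i$. Thus $r_i'\ge r_i(x+y)/\sqrt2$, that is,
$$(r_i/r_i')^2\le2\xi_i/\max(1,hz_i)^2.\tag{10}$$

By (10), this ratio is at most $1/4$ on high rows and at most $2\xi_i$ on middle rows. On low rows, $r_i'\ge(1-2K^{-3})r_i$, so the ratio is at most $1+1/K$. Using Lemma 5 and (8),
$$\operatorname{tr}(H^{-1}H')=\sum_i\tau_i\Big(\frac{r_i}{r_i'}\Big)^2\le d+\frac dK+16q\,\tau(\text{middle})-\frac34(\ell-1)\le d+1-\frac\ell2.\tag{11}$$
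Inequality (10) also gives
$$\operatorname{tr}(ZH')=\sum_iz_i^2(r_i/r_i')^2\le\Gamma:=2NK/h^2.\tag{12}$$

**Step 5: compare determinants.** Write $Z=\sum_{j=1}^t\kappa_ju_ju_j^T$, with the $u_j$ orthonormal for the inner product given by $\Sigma^{-1}$. Then $\det\Sigma'/\det\Sigma=\prod_j(1+\kappa_j)$.

Let $\Omega$ be the matrix whose columns are the $u_j$ with $\kappa_j\ge1$. Empty determinants are taken to be 1. Since $H\succeq\Sigma^{-1}$, we have $\det(\Omega^TH\Omega)\ge1$. Hadamard's inequality and (12) give
$$\det(\Omega^TH'\Omega)\le\prod_{\kappa_j\ge1}\Gamma/\kappa_j.$$

Let $G=H^{-1/2}H'H^{-1/2}$. Let $G_1$ and $G_2$ be its compressions to the range of $H^{1/2}\Omega$ and to the orthogonal complement of that range. Fischer's inequality gives $\det G\le\det G_1\det G_2$. Here
$$\det G_1=\frac{\det(\Omega^TH'\Omega)}{\det(\Omega^TH\Omega)},\qquad \ln\det G_2\le\operatorname{tr}(G_2-I)\le\operatorname{tr}G-d+t.$$
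Combining these facts with (11),
$$\ln\det(\Sigma'H')-\ln\det(\Sigma H)\le t\ln(2\Gamma)+t+1-\ell/2.$$

Now $\ln(2\Gamma)\le(14\nu+12)\ln K\le896q^3$. Together with (7) and (9), this yields
$$\begin{aligned}\Phi^*(x')\le\Psi(x',\Sigma')&\le\Phi(x)-1000\,\theta q^3t+1+\theta(896q^3t+t+1)-\theta\ell/2\\&\le\Phi(x)-\theta\ell/2\ \le\ \Phi(x)-\theta k/16.\end{aligned}$$
Thus $x\in X_J$, which proves (6). ∎

## 5. Proof of Theorem A

### Privacy

Let $T+s$ denote $T$ with one more constraint. We first show that
$$\mu_{T+s}(x)\le e\,\mu_T(x)\quad\text{whenever $x$ is not bad for }T+s.\tag{13}$$

For such $x$, some $\Sigma$ attains $\Phi_{T+s}(x)$ and has $M_{T+s}\succeq2I$. The difference $M_{T+s}-M_T$ is positive semidefinite with trace at most 1. Therefore $M_T\succeq I$, so $\Sigma$ is allowed in the definition of $\Phi_T(x)$. Deleting $s$ increases each $P_m$ by at most 1 and does not increase $\Lambda$. Hence
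$$\Phi_T(x)\le\Phi_{T+s}(x)+1-\theta\ln\frac{\det H_{T+s}(x)}{\det H_T(x)}.$$
Since $\theta\ge1$ and $H_{T+s}\succeq H_T$, this implies (13).

Now let $S_0$ have $n-1$ rows and let $S=S_0+s$. Use the same parameters for both. Then
$$f_S=(1-p)f_{S_0}+p\,\mathbb E_{T\subseteq S_0}\,\mu_{T+s}.$$
Put $g=p\,\mathbb E_{T\subseteq S_0}\big[\mu_{T+s}\mathbf 1_{\text{bad for }T+s}\big]$. By (13) and Proposition 6,
$$(1-p)f_{S_0}\le f_S\le(1+2p)f_{S_0}+g,\qquad\int g\le\frac\delta{10}\int f_S.$$
In particular,
$$(1-p)\int f_{S_0}\le\int f_S\le\frac{1+2p}{1-\delta/10}\int f_{S_0}.$$

Normalize, and use $(1+2p)/(1-p)\le e^{4p}=e^{\varepsilon/2}$. For every event $O$,
$$\Pr_S[O]\le e^{\varepsilon/2}\Pr_{S_0}[O]+\delta/10,\qquad\Pr_{S_0}[O]\le e^{\varepsilon/2}\Pr_S[O]+\delta/10.$$
Replacing a row is a deletion followed by an insertion. Since $(1+e^{1/2})/10<1$, the mechanism is $(\varepsilon,\delta)$-DP.

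### Accuracy

Let $x^*$ attain $\mathrm{OPT}_\rho$, and let $S^-$ be the set of rows with $s_i(x^*)<\rho$. We claim that for every $T\subseteq S$,
$$\int\mu_T\ge\exp\big(-\gamma|T\cap S^-|-1100\,\theta q^3d\big).\tag{14}$$

By the last statement of Lemma 4, choose $\Sigma$ with $M(x^*,\Sigma)=q\Delta I$. All deficiencies in $E$ then vanish, and $\operatorname{tr}\Sigma\le\operatorname{tr}(Q\Sigma)=q\Delta d\le K$. For $i\in T\setminus S^-$,
$$1-s_i\sqrt{w_i}\le1-s_i^2w_i=(\eta^2+a_i^T\Sigma a_i)w_i\le\frac1n+w_i\,a_i^T\Sigma a_i.$$
Summing gives $\Lambda\le|T\cap S^-|+1+q\Delta d$. Therefore
$$E(x^*,\Sigma)\le\gamma|T\cap S^-|+2+1000\,\theta q^3d.$$

Take $y$ from Lemma 5 at $x^*$ with $C=K^{-6}\Sigma$, and let $x'=x^*+y$. Then $\|y\|_Q^2\le K^{-3}$ and $\operatorname{tr}(\Sigma H(x'))\le NK^7\le K^8$. By Lemma 1(a), $M(x',\Sigma)\succeq2I$ and
$$\Phi^*(x')\le\gamma|T\cap S^-|+3+1000\,\theta q^3d+8\theta qd.$$
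Lemma 2(b), applied at $x'$ with $W=\mathbb R^d$, now gives (14).

Set $\kappa=1-p+pe^{-\gamma}\le e^{-p\gamma/2}=e^{-\varepsilon/(64q^2)}$. For every set $A$ of rows, $\mathbb E_T\,e^{-\gamma|T\cap A|}=\kappa^{|A|}$. Average (14) and (3) over $T$, using $H_T\preceq H_S$:
$$\int f_S\ge\kappa^{\mathrm{OPT}_\rho}e^{-1100\,\theta q^3d},\qquad f_S(x)\le\kappa^{\operatorname{viol}_S(\operatorname{Re}x)}\det H_S(x)\,e^{-|x|}.$$
By (4),
$$\Pr[\operatorname{viol}_S(\hat x)\ge\mathrm{OPT}_\rho+u]\le\exp\Big(1101\,\theta q^3d-\frac{\varepsilon u}{64q^2}\Big).$$
Taking $u=64q^2\big(1101\,\theta q^3d+\ln(1/\beta)\big)/\varepsilon$ proves Theorem A. ∎

## 6. Integer systems and halfspaces

### Proof of Theorem B

We use the classical perturbation argument for linear inequalities. Let
$$R_0=((d+1)U)^{d+1},\qquad \sigma=\frac1{2(d+1)R_0}.$$
Let $\mathcal C$ be the finite, public set of *all* inequalities $a^Tz\ge b$ with integer coefficients in $[-U,U]$. Every minor of its augmented matrix is at most $R_0$ in absolute value. We need two facts.

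1. Every feasible subsystem of $\mathcal C$ has a solution with $\|z\|_\infty\le R_0$. This is Cramer's rule applied to a minimal face.

2. If some $z$ satisfies $Az\ge b-\sigma\mathbf 1$ for a subsystem $(A,b)$ of $\mathcal C$, then that subsystem is feasible.

To prove the second fact, suppose the subsystem is infeasible. By Farkas' lemma, some extreme ray $y$ of $\{y\ge0:y^TA=0\}$ has $y^Tb>0$. This ray has at most $d+1$ nonzero entries, and by Cramer's rule they can be taken to be integers at most $R_0$. Then $0=y^TAz\ge1-(d+1)R_0\sigma>0$, a contradiction.

Apply Theorem A with
$$s_i(x)=\frac{dR_0\,a_i^Tx-b_i+\sigma}{d^2R_0U},\qquad\rho=\frac{\sigma}{d^2R_0U}.$$
The linear parts have norm at most 1, and the first fact gives $\mathrm{OPT}_\rho\le\mathrm{OPT}$. Also $\log\log(4n/\rho)=O(\log(2nd)+\log\log(4U))$.

Let $\hat z=dR_0\hat x$, and collect all inequalities of $\mathcal C$ that $\hat z$ satisfies to within $\sigma$. By the second fact they have a common exact solution. Output a rational solution chosen by a fixed rule.

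This last step does not use the input, so it preserves privacy. The output satisfies every input inequality with $s_i(\hat x)>0$, and Theorem A gives the stated bound. ∎

### Proof of Theorem C

Map each example $(u,y)$, with $y=\pm1$, to the inequality $y(w^Tu+w_0)\ge1$ in $d+1$ variables. A satisfied inequality is a correctly classified example. Conversely, after a shift and a scaling, any halfspace satisfies the inequalities of all the examples it classifies correctly. So $\mathrm{OPT}$ equals the minimum number of training errors.

By Theorem B, we privately obtain a halfspace whose empirical error is within $\alpha/2$ of the minimum, with probability $1-\beta/2$, from
$$n=\tilde O\big((d\lambda_U+\log(1/\beta))/(\alpha\varepsilon)\big)$$
examples.

Halfspaces have VC dimension at most $d+1$. The standard VC bounds [14] give each of the following with probability $1-\beta/2$, for an absolute constant $c$.

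- If $n\ge c(d\log(1/\alpha)+\log(1/\beta))/\alpha$, every halfspace with empirical error at most $\alpha/2$ has true error at most $\alpha$.
- If $n\ge c(d+\log(1/\beta))/\alpha^2$, all empirical errors are within $\alpha/4$ of the true errors.

The first proves the realizable case and the second proves the agnostic case. ∎

### Near-optimality of Theorem B

The following is the coordinatewise packing argument of [7], stated for integer data. Let
$$t=\Big\lfloor\frac1{2\varepsilon}\ln\frac{\min(U,\varepsilon/\delta)}4\Big\rfloor,$$
and suppose $t\ge1$ and $n\ge2dt$. Choose $c\in\{1,\dots,U\}^d$ uniformly. Take $t$ copies each of $z_j\ge c_j$ and $-z_j\ge-c_j$, and pad the system with copies of $0\ge0$.

Replacing the $2t$ rows of coordinate $j$ by $0\ge0$ makes the input independent of $c_j$. Group privacy therefore gives
$$\Pr[z_j=c_j]\le e^{2t\varepsilon}(1/U+\delta/\varepsilon)\le\tfrac12.$$
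So every $(\varepsilon,\delta)$-DP mechanism violates at least $dt/2$ constraints of this feasible system in expectation.

For small $\delta\le\varepsilon^2$ and $1/\delta\le U\le2^{1/\delta}$, this is $\Omega(d\lambda_U/\varepsilon)$. It matches Theorem B up to the factors hidden in $\tilde O$.

## 7. What remains open

The mechanism is specified as a probability distribution, and I do not know how to sample from it in polynomial time. The questions in [5, 7] about *efficient* solvers with nearly linear violation therefore remain open. It is also open whether $\log\log U$ can be replaced by $\log^*U$ while keeping nearly linear dependence on $d$.
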